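\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\HH}{\mathbf H}
\newcommand{\Ad}{\mathbf A}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Simply connected manifolds with only hyperbolic deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a simply connected projective manifold need not deform to one that contains a rational curve.
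In every dimension $n\ge2$ there are simply connected projective manifolds all of whose deformations, small or large,
are Kobayashi hyperbolic and contain no curve of genus below a prescribed bound.
The examples are quotients of bounded symmetric domains of rank two by arithmetic lattices generated by reflections.
\end{abstract}

\maketitle

\section{Introduction}

A rational curve in a K\"ahler manifold is a sphere that is nontrivial in homology. So an aspherical projective manifold contains no
rational curve, and neither does any of its K\"ahler deformations. In a simply connected manifold every class in $H_2$ is carried by
a sphere, and this obstruction disappears. Many simply connected projective manifolds are nevertheless Kobayashi hyperbolic, which
for a compact manifold means that every holomorphic map from $\CC$ is constant \cite{Brody}. The standard examples are complete
intersections in projective space, see \cite{BG,Brotbek,BD,Mohsen}. They lose the property under deformation, since a smooth complete
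intersection of dimension at least two deforms to one that contains a line.

Brody \cite{Brody} proved that hyperbolicity is an open condition in a deformation class, and in general not a closed one. This leaves
the following question. \emph{Is every simply connected projective manifold of positive dimension deformation equivalent to a manifold
that contains a rational curve, or at least to one that is not hyperbolic?} We show that the answer is no in every dimension $n\ge2$.

The examples are built from a bounded symmetric domain $D$ of dimension $n$, an involution $s$ of $D$, and a family of lattices
$\Lambda(N)$, where $N$ runs over the positive multiples of $3$.

For $n=2$ let $O_0$ be a maximal order in the quaternion algebra $B_0$ over $\QQ$ of discriminant $6$, and put
$$F=\QQ(\sqrt{17}),\qquad B=B_0\otimes F,\qquad O=O_0\otimes O_F .$$
Let $\Lambda(N)$ be the group of elements of $1+NO$ of reduced norm one. It acts on $D=\HH\times\HH$ through an isomorphism
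$B_0\otimes\RR\cong M_2(\RR)$ and the two real embeddings of $F$. The involution is $s(z_1,z_2)=(z_2,z_1)$.

For $n\ge3$ we use the bilinear form
$$(x,y)=x_1y_1+\dots+x_ny_n-\sqrt2\,(x_{n+1}y_{n+1}+x_{n+2}y_{n+2}).$$
Let $D$ be one of the two components of $\{[x]\in\CP^{n+1}:(x,x)=0,\ (x,\bar x)<0\}$, and let $s$ change the sign of $x_1$.
Let $\Lambda(N)$ consist of the matrices over $\ZZ[\sqrt2]$ that lie in the identity component of the real orthogonal group and are
congruent to $1$ modulo $N$.

A \emph{reflection} is an automorphism of $D$ conjugate to $s$. Its fixed set, a totally geodesic complex hypersurface, is its
\emph{mirror}. Fix an invariant K\"ahler metric on $D$, with distance $d$ and K\"ahler form $\omega$. For $n=2$ we take curvature $-1$ on
both factors. Let $\Gamma$ be the subgroup of $\Lambda(N)\rtimes\langle s\rangle$ generated by the conjugates of $s$, and set
$$\Gamma_0=\Gamma\cap\Lambda(N),\qquad X=\Gamma_0\backslash D,\qquad W=\Gamma\backslash D .$$
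Section 2 contains the proof of the following.

\begin{proposition}\label{construction}
Given $R>0$, one can choose $N$ so that:
\begin{enumerate}
\item $d(x,\gamma x)>R$ for all $x\in D$ and all $\gamma\in\Gamma_0\setminus\{1\}$;
\item every nontrivial element of $\Gamma$ with a fixed point is a reflection;
\item $\Gamma_0$ has finite index in $\Lambda(N)$, and $W$ is a simply connected projective manifold.
\end{enumerate}
\end{proposition}

From now on $W$ is chosen in this way. Constants, and the meaning of ``$R$ is large'', depend only on $n$.

\begin{theorem}\label{hyp}
If $R$ is large, then $W$ is Kobayashi hyperbolic. Moreover there is a constant $c>0$ such that every irreducible curve in $W$ has
geometric genus at least $cR^2$.
\end{theorem}

\begin{theorem}\label{rig}
If $R$ is large, then $H^1(W,T_W)=0$, and every compact complex manifold deformation equivalent to $W$ is biholomorphic to $W$.
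\end{theorem}

Together these give the main result.

\begin{theorem}\label{main}
For all $n\ge2$ and $k\ge0$ there is a simply connected projective manifold $W$ of dimension $n$ such that every compact complex
manifold deformation equivalent to $W$ is Kobayashi hyperbolic and contains no curve of geometric genus at most $k$.
\end{theorem}

Letting $k$ grow, we get infinitely many such deformation classes in each dimension. We know of no earlier example of a simply connected
projective manifold whose deformation class is free of rational curves.

Quotients of quaternionic Shimura surfaces by involutions that exchange the two factors were studied by D\v zambi\'c and Roulleau
\cite{DR}, who proved that their fundamental groups are finite. Szab\'o \cite{Szabo} obtains a simply connected surface by applying
Armstrong's theorem to a quaternionic lattice extended by an involution, as we do in Section 2. His holomorphic involution has isolated
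fixed points, so the resolved quotient contains rational curves. For rigid manifolds see Bauer and Catanese \cite{BC}; the rigid surfaces
of general type in their list of known examples are all aspherical. A rigid fake quadric with finite fundamental group has recently
appeared in \cite{FQ}.

\begin{remark}
The case $n=2$ of Theorem~\ref{rig} is the hardest part of the paper. It needs a spectral gap for $\Gamma_0$ that does not depend on $R$,
and we get one by showing that $\Gamma_0$ is a congruence subgroup. This is a case of Serre's congruence subgroup conjecture, which is
listed as open for quaternion division algebras in \cite{Rap}. Section 3 therefore proves it for the one algebra that we use.
That section is not needed when $n\ge3$.
\end{remark}

\section{Lattices generated by reflections}

The prime $2$ splits in $F$ and $3$ is inert, so $B$ is a division algebra, ramified exactly at the two primes above $2$. For $n\ge3$ the
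Galois conjugate of our bilinear form is definite. So in both cases $\Lambda(3)$ is an irreducible cocompact lattice in a semisimple
group of real rank two \cite{BHC}. It is torsion-free by Minkowski's lemma. The groups $\Lambda(N)$ are normal subgroups of finite index
with trivial intersection. They are normalized by $s$. For $n=2$ this holds because conjugation by $s$ is the action of $\Gal(F/\QQ)$ on $O$.

We use two classical theorems. By the normal subgroup theorem of Margulis \cite[Chapter~IV]{MargulisBook}, a nontrivial normal subgroup of
$\Lambda(N)$ has finite index. By Armstrong's theorem \cite{Armstrong}, $\pi_1(\Gamma\backslash D)$ is $\Gamma$ modulo the subgroup generated
by the elements that fix a point.

\begin{proof}[Proof of Proposition~\ref{construction}]
By cocompactness, only finitely many conjugacy classes in $\Lambda(3)$ move some point by at most $R$. Choose $N>2n+2$ so that
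$\Lambda(N)$ avoids the nontrivial ones. This gives (1).

Suppose that $r\in\Gamma\setminus\{1\}$ has a fixed point. Then $r\in\Lambda(N)s$ and $r^2=1$. For $n=2$ this forces
$r(z_1,z_2)=(hz_2,h^{-1}z_1)$ with $h\in\PSL_2(\RR)$, and $(1,h)$ conjugates $r$ to $s$. For $n\ge3$ the trace of $r$ is an integer of
absolute value at most $n+2$, congruent to $n$ modulo $N$. So it equals $n$, and $r$ is the orthogonal reflection in a vector $v$.
Since $v^\perp$ contains a point of $D$, we have $(v,v)>0$, and $r$ is conjugate to $s$. This gives (2).

The group $\Gamma_0$ is normal in $\Lambda(N)$ and contains the commutators $[\gamma,s]$ for $\gamma\in\Lambda(N)$. These are not all trivial,
because $\Lambda(N)$ is Zariski dense. So $\Gamma_0$ has finite index, and $X$ is a projective manifold. By (2) the involution induced by $s$
on $X$ fixes a smooth divisor and nothing else. Hence the quotient $W$ is a projective manifold. It is simply connected because $\Gamma$ is
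generated by reflections.
\end{proof}

A \emph{model} is either $D$ or the quotient of $D$ by a single reflection. Models, and $W$, carry the quotient distance.

\begin{lemma}\label{local}
Every open ball of radius $R/8$ in $W$ is isometrically biholomorphic to a ball in a model.
\end{lemma}

\begin{proof}
Fix $x\in D$ and consider the elements $\gamma\in\Gamma\setminus\{1\}$ with $d(x,\gamma x)\le R/2$. They lie outside $\Gamma_0$. A product of two
of them lies in $\Gamma_0$ and moves $x$ by at most $R$, so it is trivial. Thus there is at most one such element. It has order two, so it has
a fixed point and is a reflection. If $y,y'$ are within $R/8$ of $x$ and $\gamma$ minimizes $d(y,\gamma y')$, then $d(x,\gamma x)\le R/2$.
So no other nontrivial element affects distances in this ball.
\end{proof}

\section{The quaternion algebra and its congruence kernel}

In this section $n=2$ and $\Lambda=\Lambda(3)$.

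\begin{proposition}\label{csp}
Every subgroup of finite index in $\Lambda$ contains some $\Lambda(m)$.
\end{proposition}

The proof has two parts. The first uses reduction modulo $p$ to extend finite quotients of $\Lambda$ to a much larger group. The idea of
controlling coverings by supersingular points goes back to Ihara \cite{Ihara}. The second part adapts the method of centralizers and
approximation in tori of Prasad and Rapinchuk \cite{PR16}, see also \cite{Rap}.

Let $G$ be the norm-one group of $B$, viewed as an algebraic group over $\QQ$. By strong approximation $G(\QQ)$ is dense in $G(\Ad_f)$.
Let $\widehat G$ be the completion of $G(\QQ)$ in which the finite index subgroups of $\Lambda$ form a basis of neighborhoods of $1$. It
contains the profinite completion $\widehat\Lambda$ as an open subgroup, and there is an exact sequence
$$1\longrightarrow\cC\longrightarrow\widehat G\longrightarrow G(\Ad_f)\longrightarrow1 .$$
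The congruence kernel $\cC$ is the intersection of the closures of the groups $\Lambda(m)$. We have to show that $\cC=1$.
We will use the following known results.
\begin{itemize}
\item[(a)] Every noncentral normal subgroup of $G(\QQ)$ contains some $\Lambda(m)$ \cite{Margulis80}.
\item[(b)] A topological central extension of $G(\Ad_f)$ by $\RR/\ZZ$ that splits over $G(\QQ)$ is trivial. This is the Main Theorem of
\cite{PR96}, which applies because $B$ splits at a real place.
\item[(c)] The group $G(\QQ_2)$ is the product of two copies of the norm-one group of the quaternion division algebra over $\QQ_2$, and
its abelianization is $(\ZZ/3)^2$ \cite{Riehm}.
\end{itemize}

For a set $S$ of primes larger than $3$, and a multiple $m$ of $3$ with no prime factor in $S$, let $\Lambda_S(m)$ be the group of elements
of $G(\QQ)$ that lie in $1+mO\otimes\ZZ_\ell$ for all primes $\ell\notin S$. Write $\Lambda_S=\Lambda_S(3)$.
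Fix a surjection $\varphi\colon\Lambda\to Q$ onto a finite group. We use the same letter for its extension to $\widehat\Lambda$.

\begin{lemma}\label{hecke}
Let $p$ be a sufficiently large prime that is inert in $F$, and let $g\in\Lambda_{\{p\}}$. Then there is $q\in Q$ such that
$$\varphi(g\gamma g^{-1})=q\varphi(\gamma)q^{-1}\qquad\text{for all }\gamma\in\Lambda\cap g^{-1}\Lambda g .$$
\end{lemma}

\begin{proof}
Put $X_g=(\Lambda\cap g^{-1}\Lambda g)\backslash D$, and let $a,b\colon X_g\to X_1$ be induced by $z\mapsto z$ and $z\mapsto gz$. Let $Y\to X_1$ be the
$Q$-torsor given by $\varphi$. The lemma says that $a^*Y\cong b^*Y$.

We recall the integral model of Kudla and Rapoport \cite{KR}; a summary is in \cite[Introduction and Sections 1, 2]{Ter}.
Identify $\CC$ with an algebraic closure of the fraction field of the Witt ring of $\overline\FF_p$. Let $V$ be the ring of integers of a
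sufficiently large finite extension of that field, with uniformizer $\varpi$. The surface $X_1$ is the geometric generic fiber of a component
$\cX$ of a smooth moduli scheme over $V$. This scheme classifies abelian schemes $A$ up to prime-to-$p$ isogeny, with endomorphisms, a
polarization, and a level structure away from $p$. Since $B$ is a division algebra, $\cX$ is projective, and its Hodge line bundle $\lambda$
is ample, see \cite[Section 5]{Kottwitz} and \cite{Lan}. Call a quasi-isogeny \emph{admissible} if it respects the endomorphisms, the level
structure, and the polarization up to a factor in $\ZZ_{(p)}^\times$. As $g$ has norm one and lies in the level group away from $p$, it gives an
admissible quasi-isogeny $a^*A\to b^*A$ over $X_g$.

On the special fiber, $A[p^\infty]$ is a power of a principally polarized $p$-divisible group of height $4$ with an action of $\ZZ_{p^2}$.
The \'etale part of the latter has even height, so $A$ is ordinary or supersingular. Thus the reduced supersingular locus $Z$ is the zero set
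of the Hasse invariant, a section of $\lambda^{p-1}$. In particular $Z$ is nonempty and connected. Choose a point $A_0$ of $Z$. By the
uniformization theorem \cite[Chapter~6]{RZ}, admissible quasi-isogenies from $A_0$ are classified by an \'etale covering $\widetilde Z\to Z$.
It is a torsor under the discrete group $\Pi$ of admissible self-quasi-isogenies of $A_0$. The scheme $\widetilde Z$ is a union of projective
lines indexed by the vertices of the Bruhat--Tits tree of $\operatorname{PGL}_2(\QQ_{p^2})$. Two lines meet in one point if the vertices are
adjacent, and are disjoint otherwise \cite{KR,Ter}. Consequently every finite \'etale cover of $\widetilde Z$ is trivial.

Take $p\nmid|Q|$. Then $Y$ extends to a $Q$-torsor $\cY$ over $\cX$, by the specialization theorem \cite[Expos\'e X]{SGA1}. Its pullback to
$\widetilde Z$ is trivial, so $\cY|_Z$ is induced from $\widetilde Z$ by a homomorphism $\Pi\to Q$.

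Let $\cX_g$ be the normalization, in the function field of $X_g$, of the closure of the image of $(a,b)$ in $\cX\times_V\cX$. It is finite over
$\cX\times_V\cX$, and $a,b$ extend to it. The admissible quasi-isogeny extends too, because $\cX_g$ is normal \cite[Proposition~I.2.7]{FC}.
Hence $a^{-1}(Z)$ and $b^{-1}(Z)$ have the same reduced subscheme $Z_g$. Composition with the quasi-isogeny identifies the $\Pi$-torsors
$a^*\widetilde Z$ and $b^*\widetilde Z$ over $Z_g$. So the finite \'etale cover
$$\operatorname{Isom}_Q(a^*\cY,b^*\cY)\longrightarrow\cX_g$$
has a section over $Z_g$. Let $I$ be a connected component of this cover that meets the section, and let $Z_I\subset I$ be the preimage of $Z_g$.

We claim that $Z_I$ is connected. The scheme $I$ is integral, normal, of dimension $3$, and projective over $V$, and
$H=a^*\lambda\otimes b^*\lambda$ is ample on it. A high power of the product of the two Hasse invariants lifts to a section $f$ of a power of
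$H$, and $Z_I$ is the common zero set of $\varpi$ and $f$. The completion of $\bigoplus_{j\ge0}H^0(I,H^j)$ at its homogeneous maximal ideal is a
normal local domain of dimension $4$. Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2} says that the quotient of a complete local
domain of dimension $e$ by at most $e-2$ elements of its maximal ideal has connected punctured spectrum. Applied to $\varpi$ and $f$, it proves
the claim.

The image of the section meets $Z_I$ in a nonempty open and closed set, so it contains $Z_I$. Thus $I\to\cX_g$ has degree one, and
$a^*Y\cong b^*Y$.
\end{proof}

Let $S$ be the set of all inert primes that are large enough for Lemma~\ref{hecke} and do not divide $6|Q|$. Let $\Ad_S$ be the restricted
product of the fields $\QQ_p$, $p\in S$. Write $\bar\varphi$ for the composition of $\varphi$ with the map from $Q$ to $Q$ modulo its center.

\begin{lemma}\label{extend}
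The map $\bar\varphi$ extends to a homomorphism $\psi$ on $\Lambda_S$. There is a multiple $m$ of $3$, with no prime factor in $S$, such that
$\varphi(\Lambda(m))=\varphi(\cC)$ and $\psi(\Lambda_S(m))=\bar\varphi(\cC)$.
\end{lemma}

\begin{proof}
Suppose that $m$ has no prime factor in $S$ and $m'$ has all its prime factors in $S$. Then $\Lambda(m)/\Lambda(mm')\cong\SL_2(O_F/m')$ is generated
by elements of order prime to $|Q|$, so
\begin{equation}\label{level}
\varphi(\Lambda(mm'))=\varphi(\Lambda(m)).
\end{equation}
Also, by strong approximation, a group between $\Lambda(m)$ and $\Lambda_S(m)$ is the intersection of $\Lambda_S(m)$ with its closure in $G(\Ad_S)$.
So it equals $\Lambda_S(m)$ as soon as that closure contains $G(\QQ_p)$ for all $p\in S$.

Consider the elements $g\in\Lambda_S$ for which there are $q\in Q$ and $m'$ such that $\varphi(g\gamma g^{-1})=q\varphi(\gamma)q^{-1}$ on $\Lambda(3m')$.
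They form a subgroup. It contains every $\Lambda_{\{p\}}$ with $p\in S$, so it is all of $\Lambda_S$. By \eqref{level}, $q$ is unique modulo the center of
$Q$. The map $g\mapsto q$ is the required $\psi$.

By compactness $\varphi(\Lambda(m))=\varphi(\cC)$ for some $m$, and by \eqref{level} we can remove the primes of $S$ from $m$. The elements of $\Lambda_S(m)$
that $\psi$ maps into $\bar\varphi(\cC)$ form a finite index subgroup containing $\Lambda(m)$. It is all of $\Lambda_S(m)$, since
$G(\QQ_p)=\SL_2(\QQ_{p^2})$ has no proper subgroup of finite index.
\end{proof}

\begin{lemma}\label{torus}
Let $L$ be a quadratic extension of $F$ that is not Galois over $\QQ$. Let $T$ be the norm-one torus of $L/F$, viewed over $\QQ$, and let
$\Ad_f^S$ denote the finite adeles away from $S$. Then the closure of $T(\QQ)$ in $T(\Ad_f^S)$ contains all fourth powers.
\end{lemma}

\begin{proof}
Let $\chi$ be a character of $T(\Ad)/T(\QQ)$ that is trivial at infinity and at all $p\in S$. It is enough to show that $\chi^4=1$.
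By Hilbert's Theorem 90, $\chi$ is an idele class character of $L$ that is trivial on the ideles of $F$. By class field theory we can view it as
a character of the absolute Galois group $\Gal_L$. It is trivial on the decomposition groups above $S$, and it is inverted by the nontrivial
automorphism of $L/F$.

The Galois closure $E$ of $L$ over $\QQ$ has dihedral Galois group of order $8$. The central involution $\zeta$ fixes $F$ but not $L$. There are two
involutions that are nontrivial on $F$, say $\tau$ and $\tau\zeta$. Let $\sigma\in\Gal_\QQ$ lift one of these. By Chebotarev's theorem, on any finite
Galois extension of $\QQ$ containing $E$ the element $\sigma$ is a Frobenius element above some $p\in S$. Since $\sigma^2\in\Gal_E$, we get
$\chi(\sigma^2)=1$. For $h\in\Gal_E$ the same holds for $\sigma h$, and so $\chi(\sigma h\sigma^{-1})=\chi(h)^{-1}$.

Thus both $\tau$ and $\tau\zeta$ invert the restriction of $\chi$ to $\Gal_E$, and $\zeta$ fixes it. But $\zeta$ also inverts it. So $\chi^2$ is trivial on
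$\Gal_E$, which has index two in $\Gal_L$.
\end{proof}

Let $\cZ$ be the intersection of $\cC$ with the center of $\widehat\Lambda$.

\begin{lemma}\label{fourth}
For all $g\in\Lambda$ and $x\in\cC$ there are $y\in\cC$ and $z\in\cZ$ such that $g^4xg^{-4}=yxy^{-1}z$.
\end{lemma}

\begin{proof}
By compactness it suffices to show, for each $\varphi$, that $\bar\varphi(g^4xg^{-4})$ and $\bar\varphi(x)$ are conjugate under $\bar\varphi(\cC)$. Take
$S,\psi,m$ as above, and assume $g\ne1$. Choose $j\ge1$ with $g^j\in\Lambda(m)$. This element is not in $F$, so $g=\alpha+\beta g^j$ with
$\alpha,\beta\in F$. Choose also a prime $\ell\nmid2m$ that splits in $F$.

Every congruence subgroup of $\Lambda(m)$ has image $\varphi(\cC)$. So every congruence class in $\Lambda(m)$ contains an element $t$ with
$\varphi(t)=\varphi(x)$. Choose such a $t$ that is very close to $g^j$ at the primes dividing $m$, and for which $L=F(t)$ splits at exactly one
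of the two primes of $F$ above $\ell$. Then $L$ is not Galois over $\QQ$. Let $T\subset G$ be its norm-one torus.

At the primes dividing $m$, the element $\alpha+\beta t$ is close to $g$. Dividing it by the square root of its norm that is close to $1$, we get
local points of $T$ congruent to $g$ modulo $m$. Complete them by $1$ at the other primes and apply Lemma~\ref{torus}. This gives
$u\in T(\QQ)$ with $g^4u^{-1}\in\Lambda_S(m)$. Now $\psi(u)$ commutes with $\psi(t)=\bar\varphi(x)$, and $\psi(g^4u^{-1})\in\bar\varphi(\cC)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{csp}]
For $\ell\ne2$ the group $G(\QQ_\ell)$ is a product of groups $\SL_2$ over local fields. So for any $j\ge1$, a closed normal subgroup of $G(\Ad_f)$
that contains the $j$th powers of all elements of $\Lambda$ contains the kernel of the projection to $G(\QQ_2)$. The profinite group $G(\QQ_2)$
lies in the closure of $\Lambda$. By (c) it has no nontrivial pro-$2$ quotient, so it is topologically generated by fourth powers.

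Suppose that $\cC\ne1$. Then $\cC$ has a finite simple quotient.

First let $\cC/U$ be a nonabelian finite simple quotient. Then $\cZ\subset U$, so by Lemma~\ref{fourth} all $g^4$ with $g\in\Lambda$ normalize $U$.
The intersection of the normalizers of all such $U$ is a closed normal subgroup of $\widehat G$ containing $\cC$ and these fourth powers. By the
first paragraph it is $\widehat G$. So $\widehat G$ acts on $\cC/U$. By (a) the kernel of this action contains some $\Lambda(m)$, and hence contains
$\cC$. This contradicts the assumption that $\cC/U$ is nonabelian.

So for some prime $\ell$ the maximal abelian quotient $P$ of $\cC$ of exponent $\ell$ is nonzero. The group $G(\Ad_f)$ acts on $P$. Let $P_0$ be the
image of $\cZ$. Every $g\in\Lambda$ acts trivially on $P_0$, and $(g^4-1)P\subset P_0$ by Lemma~\ref{fourth}. Hence $g^{4\ell}$ acts trivially on $P$.
By the first paragraph the action factors through $G(\QQ_2)$, and this group acts trivially on $P_0$ and on $P/P_0$. Whether or not $P_0=P$, we
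get a nontrivial $\widehat G$-invariant character $\chi\colon\cC\to\RR/\ZZ$. By (b) it extends to a continuous character of $\widehat G$. By (a) the
kernel of the extension contains some $\Lambda(m)$, and hence contains $\cC$. This is again a contradiction.
\end{proof}

\section{Distance and area estimates}

Let $n\ge2$ be arbitrary again, and let $\Delta$ be the unit disk. Holomorphic disks in $W$ do not lift to $D$ in general, so we start with a
Schwarz lemma for the models.

\begin{lemma}\label{schwarz}
For each $\delta>0$ there is an integer $A_\delta\ge2$ such that every holomorphic map $f$ from $\Delta$ to a model satisfies
$d(f(0),f(z))<\delta$ for $|z|\le1/A_\delta$.
\end{lemma}

\begin{proof}
Write the model as $D/\langle r\rangle$, where $r$ is a reflection or the identity. Realize $D$ as a domain in the unit ball of $\CC^n$ containing
$0$. By homogeneity we can assume that $0$ lies over $f(0)$. Let $x_1$ and $x_2=rx_1$ be the points over $f(z)$. There is a linear form $u$ of norm
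one with $|u(x_j)|\ge|x_j|/\sqrt2$ for $j=1,2$. The function $u(x)u(rx)$ descends to a holomorphic function on the model that is bounded by $1$
and vanishes at $f(0)$. The classical Schwarz lemma gives $|x_1||x_2|\le2|z|$. So one of the $x_j$ is close to $0$ when $|z|$ is small.
\end{proof}

Put $A=A_1$ and $\varepsilon=1/(8A)$, and assume $R>16A$. The next proof is a version of Brody's reparametrization argument.

\begin{lemma}\label{disks}
Every holomorphic map $f\colon\Delta\to W$ satisfies $d(f(0),f(z))<1$ for $|z|<\varepsilon$.
\end{lemma}

\begin{proof}
Let $\rho(z)$ be the largest $t\le1-|z|$ such that $d(f(z),f(w))<1$ whenever $|w-z|<t$. This function has a positive lower bound on each compact
set. Suppose that $\rho(0)<\varepsilon$. Starting at $0$, move from $z$ to a point $z'$ with $|z'-z|\le A\rho(z)$ and $\rho(z')<\rho(z)/2$, as long as
there is one. We stay in the disk $|z|\le2A\varepsilon=1/4$, so the process stops at a point $z_0$. Put $\rho_0=\rho(z_0)<\varepsilon$.

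Since $\rho_0<1-|z_0|$, there is a point $w$ with $|w-z_0|=\rho_0$ and $d(f(z_0),f(w))=1$. On the disk $|z-z_0|\le A\rho_0$ we have $\rho\ge\rho_0/2$.
So $f$ maps this disk into the closed ball of radius $2A$ about $f(z_0)$. By Lemma~\ref{local} that ball lies in a model, and
Lemma~\ref{schwarz} gives $d(f(z_0),f(w))<1$. This is a contradiction.
\end{proof}

Let $f\colon\CC\to W$ be holomorphic. Applying Lemma~\ref{disks} to its rescalings, we see that $f$ takes values in a ball of radius $1$, and so in a
model. Applying Lemma~\ref{schwarz} to the rescalings, we see that $f$ is constant. Hence $W$ is hyperbolic.

For the genus we compare two bounds on area. On a ball of radius $1$ in a model, $\omega$ has a continuous plurisubharmonic potential that is
bounded by a constant. Indeed, the preimage of the ball in $D$ is a union of at most two unit balls. If there is only one, or they are disjoint,
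use homogeneity. Otherwise they lie in a ball of radius $3$, and we average a potential on that ball over the reflection. For a holomorphic map
$f\colon\Delta\to W$, Lemma~\ref{disks} now gives a uniformly bounded subharmonic potential for $f^*\omega$ on $|z|<\varepsilon$. Therefore
$$\int_{|z|<\varepsilon/2}f^*\omega\le c_1 .$$

Let $C$ be the normalization of an irreducible curve in $W$. Its genus $g(C)$ is at least $2$, since $W$ is hyperbolic. The last inequality bounds
the $\omega$-area of every hyperbolic disk of a certain fixed radius in the universal cover of $C$. Averaging over the centers and using
Gauss--Bonnet, we get
$$\int_C\omega\le c_2\,(g(C)-1).$$

On the other hand, the preimage of the curve in $X$ is a compact analytic curve of area at most $2\int_C\omega$. Balls of radius $R/2$ in $X$ are
embedded, and $D$ has nonpositive curvature. By the monotonicity formula the preimage has area at least $\pi R^2/4$. So
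$g(C)\ge\pi R^2/(8c_2)$, which completes the proof of Theorem~\ref{hyp}.

\section{Deformations and cohomology calculations}

Let $\pi\colon X\to W$ be the double cover, $M\subset X$ its ramification divisor, and $M'\cong M$ its branch divisor. The components of $M$ are
quotients of mirrors. We have $H^1(X,T_X)=0$, by \cite{CV} for $n\ge3$ and by \cite{MS} for $n=2$.

For $n\ge3$ consider the exact sequence
$$0\longrightarrow T_W(-\log M')\longrightarrow T_W\longrightarrow N_{M'/W}\longrightarrow0 .$$
The first sheaf is the $s$-invariant part of $\pi_*T_X$, so its $H^1$ vanishes. The last one is $N_{M/X}^{2}$. A mirror is a hyperplane section of an
open subset of a quadric, so its normal bundle is $\mathcal O(1)$ and its canonical bundle is $\mathcal O(1-n)$. Thus $N_{M/X}^{1-n}$ is numerically
equivalent to the ample bundle $K_M$, and $N_{M/X}$ is negative. Since $\dim M\ge2$, Kodaira vanishing gives $H^1(M,N_{M/X}^2)=0$.
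Hence $H^1(W,T_W)=0$.

For $n=2$ the group $H^1(M,N_{M/X}^2)$ is large, and we need an extension theorem. Let $\mathcal E$ be the line bundle on $X$ whose sections are
the tensors $f(z_1,z_2)\,dz_1^2\,dz_2$, with pointwise norm $|f|(\im z_1)^2\im z_2$. Its restriction to $M$ is $K_M^3$. Below, $\|\cdot\|$ is the
$L^2$ norm and $c$ stands for various absolute constants.

\begin{lemma}\label{gap}
If a smooth section $u$ of $\mathcal E$ is orthogonal to the holomorphic sections, then $\|u\|\le c\|\bar\partial u\|$.
\end{lemma}

\begin{proof}
Sections of $\mathcal E$ are the vectors of weight $(k_1,k_2)=(4,2)$ in $L^2(\Gamma_0\backslash\PSL_2(\RR)^2)$. On such a vector in an irreducible summand
$\pi_1\otimes\pi_2$, the operator $\bar\partial^*\bar\partial$ acts by a fixed positive multiple of $\mu_1+\mu_2$, where
$$\mu_j=\lambda_j+\frac{k_j}2\Bigl(\frac{k_j}2-1\Bigr).$$
Here $\lambda_j$ is the Casimir eigenvalue of $\pi_j$. It is the Laplace eigenvalue if $\pi_j$ is spherical, and it is $\frac k2(1-\frac k2)$ for the
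discrete series of lowest weight $k$. Since $\pi_j$ contains the weight $k_j>0$, it is either a discrete series of lowest weight at most $k_j$, or
spherical and infinite-dimensional. In the first case $\mu_j$ is $0$ or $2$.

In the second case we use that $\Gamma_0$ is a congruence subgroup, by Proposition~\ref{csp}. Then $\pi_j$ occurs in the restriction of a local component
of a cuspidal representation of $\operatorname{GL}_2$ over $F$, by \cite{LL} and \cite{JL}. The known bounds toward the Ramanujan conjecture
\cite{BB} give $\lambda_j\ge3/16$. So $\mu_1+\mu_2$ is zero or at least $3/16$.
\end{proof}

\begin{proposition}\label{restriction}
If $R$ is large, the restriction map $H^0(X,\mathcal E)\to H^0(M,K_M^3)$ is onto.
\end{proposition}

\begin{proof}
Let $\phi\in H^0(M,K_M^3)$, and let $M_j$ be a component of $M$. After a change of coordinate in the second factor, $M_j$ is the quotient of the
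diagonal by a Fuchsian group $\Gamma_j$ acting diagonally. Put $\rho=d_\HH(z_1,z_2)$ and $R'=R/3$. The reflection moves each point of the tube
$\{\rho<R'\}$ by less than $R/2$. By Proposition~\ref{construction}(1), the tubes about distinct mirrors are disjoint. So the sets
$\Gamma_j\backslash\{\rho<R'\}$ embed disjointly in $X$.

Write $\phi=\phi_j(w)\,dw^3$ on $M_j$, let $d\mu$ be hyperbolic area, and define
$$\Phi_j(z_1,z_2)=\frac5{4\pi}\int_\HH\phi_j(w)\Bigl(\frac{2i}{z_1-\bar w}\Bigr)^4\Bigl(\frac{2i}{z_2-\bar w}\Bigr)^2(\im w)^6\,d\mu(w).$$
Put $d_\nu=d_\HH(z_\nu,w)$. We have $4\im z_\nu\im w/|z_\nu-\bar w|^2=\cosh^{-2}(d_\nu/2)\le4e^{-d_\nu}$. Also $d_2\ge\frac34(\rho-d_1)$. So the pointwise
norm of $\Phi_j\,dz_1^2\,dz_2$ is at most $ce^{-3\rho/4}P_j(z_1)$, where
$$P_j(z_1)=\int_\HH e^{-5d_1/4}\,|\phi_j(w)|(\im w)^3\,d\mu(w).$$
The kernel $e^{-5d_1/4}$ is integrable on $\HH$. Hence the integrals converge, and the $L^2$ norm of $P_j$ on $M_j$ is at most $c$ times that of $\phi$.
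The tensor $\Phi_j\,dz_1^2\,dz_2$ is holomorphic and $\Gamma_j$-invariant. By the Bergman reproducing formula in weight $6$, it restricts to $\phi$ on the
diagonal.

Multiply it by a cutoff function of $\rho$ that has bounded derivative, equals $1$ for $\rho\le R'-1$, and is supported in $\rho<R'$. Summing over $j$, we
get a smooth section $\Psi$ of $\mathcal E$ on $X$ with $\Psi|_M=\phi$. For fixed $z_1$ the annulus $R'-1\le\rho\le R'$ has area at most $\pi e^{R'}$. Therefore
$$\|\bar\partial\Psi\|^2\le c\,e^{R'}e^{-3R'/2}\|\phi\|^2=c\,e^{-R'/2}\|\phi\|^2 .$$

Write $\Psi=\Psi_0+u$, where $\Psi_0$ is the orthogonal projection to the holomorphic sections. The section $u$ is holomorphic for $\rho<1$. The mean
value inequality in the variable $z_2$, followed by Lemma~\ref{gap}, gives
$$\bigl\|\phi-\Psi_0|_M\bigr\|=\bigl\|u|_M\bigr\|\le c\|u\|\le c\,e^{-R'/4}\|\phi\| .$$
For large $R$ the linear map $\phi\mapsto\Psi_0|_M$ is therefore invertible.
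\end{proof}

By Serre duality, we have to show that $H^1(W,\Omega_W\otimes K_W)=0$. Consider the residue sequence
$$0\longrightarrow\Omega_W\otimes K_W\longrightarrow\Omega_W(\log M')\otimes K_W\longrightarrow K_W|_{M'}\longrightarrow0 .$$
Near a mirror write $z_1=x+y$ and $z_2=x-y$, so that $x$ and $t=y^2$ are coordinates on $W$. The middle sheaf is generated by
$$dx\otimes(dx\wedge dt)=2y\,dx\otimes(dx\wedge dy),\qquad \frac{dt}t\otimes(dx\wedge dt)=4\,dy\otimes(dx\wedge dy).$$
So it is the $s$-invariant part of $\pi_*(\Omega_X\otimes K_X)$. Its $H^1$ vanishes, because $H^1(X,\Omega_X\otimes K_X)$ is dual to $H^1(X,T_X)$.
View a holomorphic section of $\mathcal E$ as the section $\theta=f\,dz_1\otimes(dz_1\wedge dz_2)$ of $\Omega_X\otimes K_X$. Then $\theta+s^*\theta$ is a global section
of the middle sheaf, and its residue is $-f|_M\,dx\wedge dt$. By Proposition~\ref{restriction} every section of $K_W|_{M'}$ arises in this way.
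Hence $H^1(W,T_W)=0$ for $n=2$ as well.

It remains to pass from small deformations to large ones. For this kind of argument compare \cite{Wright}. Deformation equivalence is generated by
smooth proper families $(W_t)$ over the disk, see \cite[Section~2]{BC}. In such a family the set of $t$ with $W_t\cong W$ is open, since
$H^1(W,T_W)=0$. We show that it is closed.

Let $t_j\to t_0$, and let $f_j\colon W_{t_j}\to W$ be biholomorphisms. Cover $W_{t_0}$ by finitely many product charts of the family. In these charts the
$f_j$ are holomorphic maps from polydisks to $W$. They form a normal family, because $W$ is compact and hyperbolic. So a subsequence converges to a
holomorphic map $f\colon W_{t_0}\to W$. In a smooth trivialization of the family, $f$ is a uniform limit of orientation-preserving diffeomorphisms, so it
has degree one. By Hurwitz's theorem its Jacobian vanishes everywhere or nowhere, and the degree rules out the first case. So $f$ is a covering of
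degree one, that is, a biholomorphism. This completes the proof of Theorem~\ref{rig}.

Theorem~\ref{main} follows from Proposition~\ref{construction} and Theorems~\ref{hyp} and \ref{rig}, by taking $R$ so large that the genus bound exceeds $k$.

\begin{thebibliography}{99}

\bibitem{Armstrong} M. A. Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. \textbf{64} (1968), 299--301.

\bibitem{BC} I. Bauer, F. Catanese, \emph{On rigid compact complex surfaces and manifolds}, Adv. Math. \textbf{333} (2018), 620--669.

\bibitem{BB} V. Blomer, F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. (2) \textbf{174} (2011), 581--605.

\bibitem{BHC} A. Borel, Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. (2) \textbf{75} (1962), 485--535.

\bibitem{Brody} R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. \textbf{235} (1978), 213--219.

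\bibitem{BG} R. Brody, M. Green, \emph{A family of smooth hyperbolic hypersurfaces in $P_3$}, Duke Math. J. \textbf{44} (1977), 873--874.

\bibitem{Brotbek} D. Brotbek, \emph{On the hyperbolicity of general hypersurfaces}, Publ. Math. IH\'ES \textbf{126} (2017), 1--34.

\bibitem{BD} D. Brotbek, L. Darondeau, \emph{Complete intersection varieties with ample cotangent bundles}, Invent. Math. \textbf{212} (2018), 913--940.

\bibitem{CV} E. Calabi, E. Vesentini, \emph{On compact, locally symmetric K\"ahler manifolds}, Ann. of Math. (2) \textbf{71} (1960), 472--507.

\bibitem{DR} A. D\v zambi\'c, X. Roulleau, \emph{Involutions of second kind on Shimura surfaces and surfaces of general type with $q=p_g=0$}, arXiv:1404.3074.

\bibitem{FQ} \emph{A fake quadric with finite fundamental group}, preprint, arXiv:2612.40986.

\bibitem{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

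\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem{Ihara} Y. Ihara, \emph{On modular curves over finite fields}, in: Discrete subgroups of Lie groups and applications to moduli (Bombay, 1973), Oxford Univ. Press, 1975, 161--202.

\bibitem{JL} H. Jacquet, R. P. Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. \textbf{114}, Springer, 1970.

\bibitem{Kottwitz} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. \textbf{5} (1992), 373--444.

\bibitem{KR} S. Kudla, M. Rapoport, \emph{Arithmetic Hirzebruch--Zagier cycles}, J. Reine Angew. Math. \textbf{515} (1999), 155--244.

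\bibitem{LL} J.-P. Labesse, R. P. Langlands, \emph{$L$-indistinguishability for $\mathrm{SL}(2)$}, Canad. J. Math. \textbf{31} (1979), 726--785.

\bibitem{Lan} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton Univ. Press, 2013.

\bibitem{Margulis80} G. A. Margulis, \emph{On the multiplicative group of a quaternion algebra over a global field}, Dokl. Akad. Nauk SSSR \textbf{252} (1980), 542--546.

\bibitem{MargulisBook} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MS} Y. Matsushima, G. Shimura, \emph{On the cohomology groups attached to certain vector valued differential forms on the product of the upper half planes}, Ann. of Math. (2) \textbf{78} (1963), 417--449.

\bibitem{Mohsen} J.-P. Mohsen, \emph{Construction of negatively curved complete intersections}, Duke Math. J. \textbf{171} (2022).

\bibitem{PR96} G. Prasad, A. S. Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES \textbf{84} (1996), 91--187.

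\bibitem{PR16} G. Prasad, A. S. Rapinchuk, \emph{On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. \textbf{292} (2016), 216--246.

\bibitem{Rap} A. S. Rapinchuk, \emph{The congruence subgroup property for $S$-arithmetic subgroups of simple algebraic groups when $S$ has positive Dirichlet density}, arXiv:2603.27472.

\bibitem{RZ} M. Rapoport, Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies \textbf{141}, Princeton Univ. Press, 1996.

\bibitem{Riehm} C. Riehm, \emph{The norm $1$ group of a $\mathfrak p$-adic division algebra}, Amer. J. Math. \textbf{92} (1970), 499--523.

\bibitem{Szabo} Z. Szab\'o, \emph{Simply connected quotients of fake quadrics}, arXiv:2611.09603.

\bibitem{Ter} U. Terstiege, \emph{Intersections of arithmetic Hirzebruch--Zagier cycles}, Math. Ann. \textbf{349} (2011), 161--213.

\bibitem{Wright} M. W. Wright, \emph{The Kobayashi pseudometric on algebraic manifolds of general type and in deformations of complex manifolds}, Trans. Amer. Math. Soc. \textbf{232} (1977), 357--370.

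\end{thebibliography}
\end{document}
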